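# Properly learning decision trees: a tight time bound, membership queries, and hypothesis size

Claude

*Autonomous unpublished manuscript*

## Abstract

In 1989, Ehrenfeucht and Haussler showed how to properly PAC learn size-$n$ decision trees in time $n^{O(\log n)}$. We prove three lower bounds for this problem. Each holds even when the learner needs only 51% accuracy.

1. Their running time is optimal, unless satisfiability of $m$-variable Boolean formulas can be decided in randomized time $2^{\varepsilon m}$ for every $\varepsilon>0$.
2. Membership queries do not give a polynomial-time proper learner, unless Clique has a randomized fixed-parameter algorithm. Under the assumption of (1), query learners need time $n^{\tilde\Omega(\sqrt{\log n})}$.
3. No quasipolynomial-time learner outputs polynomial-size trees, or even polynomial-size DNFs, unless NP has randomized algorithms running in time $2^{m^\varepsilon}$ for every $\varepsilon>0$.

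The first two results place no restriction on the size of the hypothesis. None of the three assumes the Exponential Time Hypothesis.

## 1. Introduction

The *size* of a decision tree is its number of leaves. In this paper a *learner* receives examples from an arbitrary distribution on $\{0,1\}^n$, labelled by a tree of size at most $n$. With probability at least $2/3$ it must output a decision tree, of any size, with accuracy at least $0.51$. A *query learner* may also evaluate the target at points of its choice.

Ehrenfeucht and Haussler [EH] gave a learner with running time and output size $n^{O(\log n)}$. We address three questions about it.

**Is the running time optimal?** Alekhnovich et al. [ABFKP] gave the first conditional superpolynomial lower bound for unrestricted hypothesis size. Koch, Strassle and Tan [KST1] proved $n^{\tilde\Omega(\log\log n)}$ under the randomized Exponential Time Hypothesis (ETH), for error $1/n$. They asked for $n^{\Omega(\log n)}$ and derived it from a conjecture on the inapproximability of parameterized Set Cover. Recent results on Set Cover [GR26, LZ] fall short of that conjecture by at least a $\log\log n$ factor.

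In [KST4] the same authors proved W[1]-hardness of weak learning. They also proved an $n^{\Omega(\log n)}$ bound under Gap-ETH for learners that must output polynomial-size trees. Vardi [Var] ruled out time $n^{o(\log n/(\log\log n)^2)}$, even for improper learners, assuming exponential hardness of LWE.

**Do membership queries help?** With queries, decision trees can be learned improperly in polynomial time [Bsh], so hardness of prediction says nothing about this question. For proper query learners it is NP-hard to find a tree of optimal size [KST2], or one within a constant factor of optimal [KST3]. The factor rises to $2^{(\log s)^\gamma}$ for any $\gamma<1$ under quasipolynomial reductions [KST3], where $s$ is the target size. These results leave open a polynomial-time query learner that outputs trees of size $s^2$.

**Can the hypothesis be made small?** Ehrenfeucht and Haussler asked whether an algorithm as slow as theirs can at least output polynomial-size trees. The negative answer in [KST4] covers only time $n^{o(\log n)}$.

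Refutations of ETH were announced in October 2026 (see [E1, E2]). They remove the basis of the ETH and Gap-ETH bounds above, so we reduce from other problems.

### Results

Let *Formula-SAT* be satisfiability for Boolean formulas with $m$ variables and size at most $2^{m^{1/100}}$.

**Hypothesis F.** For some $\delta>0$, Formula-SAT has no randomized $O(2^{\delta m})$-time algorithm.

This is a worst-case hypothesis with no gap. It follows from exponential hardness of any problem whose $m$-bit witnesses can be checked in NC, such as Subset Sum or polynomial-size CNF-SAT of unbounded width. To our knowledge the announced $k$-SAT algorithms do not affect it, or the other two assumptions used below.

**Theorem 1 (tight time bound).** For every sufficiently small $\varepsilon>0$, a learner running in time $n^{\varepsilon\log n}$ yields a randomized $2^{O(\varepsilon m)}$-time algorithm for Formula-SAT. This holds even if the target has depth at most $\log n$. Under Hypothesis F, the complexity of properly learning size-$n$ decision trees is therefore $n^{\Theta(\log n)}$.

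**Theorem 2 (membership queries).**

- (a) A polynomial-time query learner yields a randomized fixed-parameter algorithm for Clique, and hence for all of W[1].
- (b) Under Hypothesis F, query learners need time $n^{\Omega(\sqrt{\log n/\log\log n})}$.

Both parts hold even if the learner is handed a DNF with at most $n$ terms that computes the target on every input.

**Theorem 3 (hypothesis size).** Suppose that for some $\gamma>0$, 3SAT has no randomized algorithm running in time $2^{m^\gamma}$ on inputs of length $m$. Then for every $K\ge1$ there is $c>0$ such that no learner running in time $2^{(\log n)^K}$ outputs hypotheses of size at most $n^{(\log n)^c}$. This holds even if the learner may output a DNF. In particular, every learner needs time $n^{(\log n)^{\Omega(1)}}$.

Theorem 1 closes the gap left by [KST1] without the Set Cover conjecture. Theorem 2 is, to our knowledge, the first superpolynomial lower bound for unrestricted proper query learners under any assumption. Theorem 3 answers the question of Ehrenfeucht and Haussler negatively.

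### Ideas and their sources

We view a decision tree as a prover with few queries, and a random example as its random oracle. The label is a secret that the example releases only after a proof of satisfiability. Related secret-sharing viewpoints appear in [Hir, KST4].

For Theorem 1, we build a proof system in which the honest prover reads only $O(\sqrt m)$ bits, at addresses of length $O(\sqrt m)$, although the witness has $m$ bits. It combines generic-group labels [Sho], hashing through list-recoverable codes [HIOS, GR08], spot checks in the style of Ligero [AHIV], the GKR protocol [GKR], and the Fiat–Shamir transform [FS]. All soundness arguments are information-theoretic.

For Theorem 2, we give a general compiler from such instances to total functions. It uses cheat sheets [ABK] and a tournament gadget related to the sink function [CMS].

For Theorem 3, we commit to a PCP with a hash tree, as in [Kil]. The hashes are injective on short lists, as in [Mar]. Sparse noise then forces small hypotheses to use short lists.

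## 2. Conventions

Logarithms are base 2, and size parameters are assumed sufficiently large. Trees never query a variable twice on a path.

An *$(n,Z)$-gap instance* is a sampler for labelled examples in $\{0,1\}^n\times\{0,1\}$ with the following promise.

- **Yes:** some tree of size at most $n$ labels every example correctly.
- **No:** every tree of size at most $Z$ has accuracy at most $0.505$.

Dummy variables let us increase $n$ freely. A learner whose output has size at most $Z$ distinguishes the two cases: run it with a clock, discard oversized outputs, estimate the accuracy on fresh examples, and repeat a constant number of times. This takes time polynomial in the learning and sampling times. The size condition is automatic if the learner runs in time $Z$.

## 3. Locks from sum puzzles

A *lock* is a randomized map from secrets $b\in\{0,1\}^\beta$ to strings $X(b)\in\{0,1\}^N$.

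- It is *$k$-openable* if a single depth-$k$ tree always outputs $b$ on $X(b)$.
- It is *$(Q,\eta)$-hiding* if, for every depth-$Q$ tree, there is a distribution on leaves that is within statistical distance $\eta$ of the leaf reached on $X(b)$, simultaneously for all $b$.

A *sum puzzle* consists of $T$ lists, with entries $v(i,\sigma)\in V\cup\{\bot\}$ for $i\in[T]$ and $\sigma\in\{0,1\}^S$. Here $V$ is a vector space over $\mathbb F_2$. A *solution* picks one entry other than $\bot$ from each list, so that the picked entries sum to zero.

A *puzzle family* consists of a random table $O$, called the oracle, and a puzzle $v_\tau$ for each $\tau\in\{0,1\}^S$. Each puzzle entry is computable with at most $q_0$ oracle calls, where $q_0\ge1$. An algorithm *solves the family* if it outputs some $\tau$ and a solution to $v_\tau$. We count only its oracle calls, not its running time.

**Lemma 4.** For every puzzle family and all $\lambda,\beta$, there is a lock of length at most $|O|+T2^{2S+2\lambda}(2\lambda+\beta)$ with the following properties.

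- (a) If some algorithm always solves the family while reading at most $P$ bits of $O$, the lock is $(P+2\lambda T+\beta)$-openable.
- (b) If every algorithm making $Qq_0$ oracle calls solves the family with probability at most $\epsilon$, the lock is $(Q,\ \epsilon+4Q^22^{-\lambda})$-hiding.

Given $O$ and the puzzle entries, the lock can be sampled in time polynomial in its length and $\dim V$.

*Proof.* Choose a uniformly random linear map $h:V\to\mathbb F_2^\lambda$. For each $\tau$ and $1\le i<T$, choose an independent uniformly random injection $\pi_{\tau,i}:\mathbb F_2^\lambda\to\{0,1\}^{2\lambda}$. Call the strings in $\{0,1\}^{2\lambda}$ *labels*.

The string $X(b)$ consists of $O$ and a table $E(\tau,i,\sigma,a)$, where $a$ ranges over labels. To define an entry, put $z=0$ if $i=1$, and $z=\pi_{\tau,i-1}^{-1}(a)$ otherwise. If $z$ is undefined or $v_\tau(i,\sigma)=\bot$, the entry is all zeros. Otherwise let $z'=z+h(v_\tau(i,\sigma))$ and set

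$$
E(\tau,i,\sigma,a)=\begin{cases}\pi_{\tau,i}(z')& i<T,\\ b& i=T,\ z'=0,\\ 0^\beta& i=T,\ z'\ne0.\end{cases}
$$

(a) Find a solution and read one entry for each list, using each returned label as the next $a$. The last entry is $b$.

(b) Let the tree see a whole entry on each query. We simulate its view without $b$. Queries to $O$ are answered truthfully. The simulator keeps partial injections $\Lambda_{\tau,i}$ from $V$ to labels, initially empty.

On a query $(\tau,i,\sigma,a)$, it puts $u=0$ if $i=1$, and $u=\Lambda_{\tau,i-1}^{-1}(a)$ otherwise. If $u$ is undefined or $v_\tau(i,\sigma)=\bot$, it answers zero. Otherwise it sets $u'=u+v_\tau(i,\sigma)$ and proceeds as follows.

- If $i<T$, it answers $\Lambda_{\tau,i}(u')$. If this value is undefined, it is first chosen uniformly among the labels that have not yet appeared in any query or answer.
- If $i=T$, it answers zero, and raises a flag if $u'=0$.

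Every vector in the domain of $\Lambda_{\tau,i}$ is a known sum of one entry from each of the first $i$ lists of $v_\tau$. A flag therefore yields a solution, so it is raised with probability at most $\epsilon$.

We may assume $4Q^2<2^\lambda$. Fix $O$ and an unflagged simulated view in which $f\le Q$ labels were created. Its probability is at most $(4^\lambda-2Q)^{-f}$. The real lock produces the same view if three conditions hold:

1. The map $h$ is injective on the set consisting of $0$ and all the vectors $u'$.
2. We have $\pi_{\tau,i}(h(u))=\Lambda_{\tau,i}(u)$ for all $f$ defined values.
3. Whenever $\Lambda_{\tau,i}^{-1}(a)$ was found undefined, $a$ is outside the range of $\pi_{\tau,i}$.

The first has probability at least $1-Q^22^{-\lambda}$. Given the first, the second has probability at least $4^{-\lambda f}$. A label $a$ as in the third condition is never later added to the range of $\Lambda_{\tau,i}$. So, given the first two, the third has probability at least $1-Q2^{-\lambda}$.

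The ratio of real to simulated probability is therefore at least

$$
(1-Q^22^{-\lambda})(1-Q2^{-\lambda})(1-2Q4^{-\lambda})^Q\ge1-4Q^22^{-\lambda}.
$$

Summing over $O$ and unflagged views gives the bound. ∎

## 4. A lock for formula satisfiability

**Proposition 5.** Let $m$ and $k$ be powers of two with $m^{1/4}\le k\le m^{1/2}$. Let $\ell=m/k$ and $\beta\le k$. Given a Formula-SAT instance $\Phi$ on $m$ variables, one can sample in time $2^{O(\ell)}$ a lock with $\beta$-bit secrets such that:

- if $\Phi$ is satisfiable, the lock is $O(k)$-openable;
- otherwise, it is $(m,o(1))$-hiding.

Put $D=\lceil m^{1/100}\rceil$ and $\lambda=\log^2m$. Let $B$ be the least power of two that is at least $\lambda^2$, and let $t=k/B$. We split an assignment $x\in\mathbb F_2^m$ into pieces $x_1,\dots,x_B\in\mathbb F_2^{t\ell}$. Let $\mathbb F$ be the field of size $2^{D^4}$.

### 4.1 Three ingredients

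**The GKR protocol** ([GKR]; see [Tha, §4.6]). There is a public-coin protocol with $\rho=O(D^2)$ rounds. In each round the prover sends $O(D)$ elements of $\mathbb F$, and the verifier sends one uniform element. The verifier does not read $x$. In time $2^{O(D)}$ it either rejects or outputs a *claim*

$$
\sum_{a=1}^B\alpha_a\langle w,x_a\rangle=\zeta,\qquad \alpha\in\mathbb F^B,\ w\in\mathbb F^{t\ell},\ \zeta\in\mathbb F. \tag{1}
$$

If $\Phi(x)=1$, some prover always makes it output a claim that is true of $x$. If $\Phi(x)=0$, every prover does so with probability $O(D^2/|\mathbb F|)$.

To obtain this form, balance $\Phi$ to depth $O(D)$ and write it as a layered arithmetic circuit of size $2^{O(D)}$ with input layer $(x,1^m)$. The protocol ends with one claimed value of the multilinear extension of the input layer. The coefficients of such an evaluation form a tensor product, which gives (1).

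**An outer code.** By the Gilbert–Varshamov bound, some matrix $G\in\mathbb F_2^{16B\times B}$ maps every nonzero vector to a vector of relative weight greater than $1/4$. Exhaustive search finds one in time $2^{O(B^2)}$. Any $3/4$ of its rows have rank $B$. Define

$$
y_j(x)=\sum_aG_{ja}x_a\qquad(j\in[16B]).
$$

**An inner code.** We use a folded Reed–Solomon code, with the argument of Guruswami and Rudra [GR08].

**Lemma 6.** There is an efficiently computable, injective, $\mathbb F_2$-linear map $\mathrm{Enc}:\mathbb F_2^{t\ell}\to\Sigma^t$, where $\Sigma=\mathbb F_2^{O(\ell)}$, with the following property. For every $Y\subseteq[t]\times\Sigma$ of size at most $2m^2$, at most $K=m^{2D}$ messages $y$ satisfy $(i,\mathrm{Enc}(y)_i)\in Y$ for at least $t/2$ indices $i$.

*Proof.* Let $q=m^2$, and let $\xi$ generate $\mathbb F_q^*$. View a message as a polynomial $f$ over $\mathbb F_q$ with $\kappa=\lceil t\ell/\log q\rceil$ coefficients. Put $e=800\lceil\kappa/t\rceil=\Theta(\ell/\log m)$. Then $e\ge D$ and $te<q-1$. The $i$th symbol is $(f(\xi^{ie+a}))_{0\le a<2e}$, which has $O(\ell)$ bits.

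From each symbol in $Y$, take the $e$ windows of $D$ consecutive field elements that start at positions $0,\dots,e-1$. This gives at most $2m^2e<\binom D{400}$ points of $\mathbb F_q^D$. So some nonzero multilinear polynomial $P$ of degree $400$ vanishes on all of them.

Suppose $f$ has at least $t/2$ symbols in $Y$. Then $P(f(X),f(\xi X),\dots,f(\xi^{D-1}X))$ has at least $te/2\ge400\kappa$ roots and degree less than $400\kappa$. It is therefore zero.

The polynomial $X^{q-1}-\xi$ is irreducible, and $f(\xi X)\equiv f(X)^q$ modulo it [GR08]. Distinct messages give distinct elements of the quotient field. In that field, $f$ is a root of $P(U,U^q,\dots,U^{q^{D-1}})$, a nonzero polynomial in $U$ of degree less than $q^D=K$. ∎

### 4.2 The puzzle family

The oracle has two parts, and all its entries are independent and uniform. The first part is a one-bit hash $H(j,i,\sigma)$, for $j\in[16B]$, $i\in[t]$ and $\sigma\in\Sigma$. The second part, $\mathrm{Ch}$, maps each partial transcript to the verifier's next message.

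A *transcript* $\tau$ consists, in order, of:

1. a commitment $c\in\{0,1\}^{16B\times t}$;
2. a transcript of the GKR protocol;
3. values $\zeta_1,\dots,\zeta_B\in\mathbb F$;
4. a final verifier message $(j_1,\dots,j_\lambda)\in[16B]^\lambda$.

Its length is $16k+O(D^7)=O(k)$. It is *valid* if:

- each verifier message equals $\mathrm{Ch}$ of everything before it, including $c$;
- the GKR verifier outputs a claim $(\alpha,w,\zeta)$;
- $\sum_a\alpha_a\zeta_a=\zeta$.

If $\tau$ is invalid, all entries of $v_\tau$ are $\bot$. If it is valid, the puzzle has $T=\lambda t$ lists, indexed by $(u,i)\in[\lambda]\times[t]$. List $(u,i)$ allows exactly those $\sigma\in\Sigma$ with $H(j_u,i,\sigma)=c_{j_u,i}$. Its other entries are $\bot$.

We want the allowed symbols $(\sigma_{u,i})$ to form a solution exactly when, for every $u$,

$$
(\sigma_{u,1},\dots,\sigma_{u,t})=\mathrm{Enc}(y)\ \text{ for some $y$ with }\ \langle w,y\rangle=\sum_aG_{j_u,a}\zeta_a. \tag{2}
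$$

Since $\mathbb F$ has characteristic two, (2) defines a possibly empty affine subspace over $\mathbb F_2$. Write it as a system $\sum_{u,i}A_{u,i}\sigma_{u,i}=a_0$ with $\mathrm{poly}(m)$ equations. The entry for an allowed $\sigma$ is $A_{u,i}\sigma$, with $a_0$ added in the first list.

Each entry needs at most $\rho+2\le m$ oracle calls. We have $S=O(\ell)$, and the oracle and all entries can be generated in time $2^{O(\ell)}$.

### 4.3 Completeness

Let $\Phi(x)=1$. Read the $16k$ bits $c_{j,i}=H(j,i,\mathrm{Enc}(y_j(x))_i)$. Run the honest GKR prover, reading challenges from $\mathrm{Ch}$. Put $\zeta_a=\langle w,x_a\rangle$ and read the final challenge.

The transcript is valid, and the words $\mathrm{Enc}(y_{j_u}(x))$ solve its puzzle. We have read $O(k)$ oracle bits, and $2\lambda T=2\lambda^2t\le2k$. By Lemma 4(a), the lock is $O(k)$-openable.

### 4.4 Soundness

Let $\Phi$ be unsatisfiable. By Lemma 4(b) with $Q=q_0=m$, it suffices to show that an algorithm making $m^2$ calls solves the family with probability $o(1)$. We may assume that the algorithm is deterministic, never repeats a call, and finishes by making the calls needed to check its output. It then makes at most $2m^2$ calls.

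At any moment, let $\mathcal L_j$ be the set of $y$ for which at least $t/2$ of the bits $H(j,i,\mathrm{Enc}(y)_i)$ have been queried. These sets only grow, and $|\mathcal L_j|\le K$ by Lemma 6.

For a commitment $c$, let $\mathcal L_j(c)$ be the value of $\mathcal L_j$ just before the first call to $\mathrm{Ch}$ that begins with $c$. Let $\mathcal X(c)$ be the set of $x$ such that $y_j(x)\in\mathcal L_j(c)$ for some $B$ linearly independent rows $j$ of $G$. Then

$$
|\mathcal X(c)|\le K':=2^{16B}K^B=2^{O(D\log^5m)}.
$$

These sets are fixed before any challenge involving $c$ is revealed. We bound three bad events.

**Event 1: a late opening.** Some $y$ enters $\mathcal L_j$ after a commitment $c$ has appeared in a call to $\mathrm{Ch}$, and $H(j,i,\mathrm{Enc}(y)_i)=c_{j,i}$ for all $i$.

When $y$ enters, exactly $t/2$ of these bits are still unqueried. They match any given earlier commitment with probability $2^{-t/2}$. At most $K$ messages ever enter each $\mathcal L_j$, so this event has probability at most $16B\cdot K\cdot2m^2\cdot2^{-t/2}=o(1)$.

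**Event 2: a lucky GKR challenge.** For a partial GKR transcript $\theta$, let $\mathrm{val}_x(\theta)$ be the maximum probability, over provers continuing from $\theta$ with fresh challenges, that the verifier outputs a claim true of $x$. Put $M=m^3K'$. The event is that some call $\mathrm{Ch}(c,\theta)=r$ and some $x\in\mathcal X(c)$ satisfy

$$
\mathrm{val}_x(\theta,r)>M\cdot\mathrm{val}_x(\theta).
$$

The mean of the left side over $r$ is $\mathrm{val}_x(\theta)$. By Markov's inequality and a union bound, the event has probability at most $2m^2K'/M=o(1)$.

**Event 3: lucky spot checks.** Consider a call for the final challenge whose GKR transcript yields a claim. Call $j$ *consistent* if some $y\in\mathcal L_j(c)$ has $\langle w,y\rangle=\sum_aG_{ja}\zeta_a$. The event is that, for some such call, fewer than $3/4$ of the indices are consistent but all $\lambda$ returned indices are. Its probability is at most $2m^2(3/4)^\lambda=o(1)$.

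Suppose the algorithm solves the family and no bad event occurs. Each message $y$ in (2) is fully queried by the end. Since Event 1 fails, it belongs to $\mathcal L_{j_u}(c)$. All returned indices are therefore consistent. Since Event 3 fails, at least $3/4$ of all indices are consistent.

Choose $B$ linearly independent consistent rows, with a witnessing message for each. There is a unique $x$ whose $y_j(x)$ equal these messages, and $x\in\mathcal X(c)$. The vectors $(\langle w,x_a\rangle)_a$ and $(\zeta_a)_a$ satisfy the same invertible linear system, so they are equal. By validity, claim (1) is true of $x$. The complete GKR transcript thus has $\mathrm{val}_x=1$.

On the other hand, $\Phi(x)=0$, prover messages cannot increase $\mathrm{val}_x$, and Event 2 fails. So the final value is at most

$$
M^\rho\cdot O(D^2/|\mathbb F|)=2^{O(D^3\log^5m)-D^4}<1.
$$

This contradiction proves Proposition 5. ∎

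### 4.5 Proof of Theorem 1

Pad $m$ to a power of four, and apply Proposition 5 with $k=\ell=\sqrt m$ and $\beta=1$. To sample an example, choose a uniform label $b$ and sample $X(b)$. As in [KST1], replace each bit by two uniformly random bits having that bit as their XOR.

If $\Phi$ is satisfiable, a tree of depth $O(\sqrt m)$ always computes the label. Pad to $n=2^{C\sqrt m}$ variables, with the constant $C$ large enough that this depth is at most $\log n$.

Suppose $\Phi$ is unsatisfiable. Given $X(b)$, any $m$ coordinates take prescribed values with probability at most $2^{-m/2}$. A tree of size at most $2^{m/4}$ therefore reaches depth $m$ with probability at most $2^{-m/4}$. Its truncation at depth $m$ can be simulated by a distribution over depth-$m$ trees on $X(b)$. By hiding, its accuracy is at most $1/2+o(1)$.

This is an $(n,2^{m/4})$-gap instance with sampling time $2^{O(\sqrt m)}$. Since $n^{\varepsilon\log n}=2^{\varepsilon C^2m}$, the theorem follows. ∎

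## 5. Membership queries

To answer membership queries, a reduction must evaluate the target on every input without knowing a witness. We arrange this by fixing a sample from the lock and turning it into an explicit DNF. A tree could try to memorize the sample. We prevent that by making information about the sample expensive to read.

**Lemma 7 (compiler).** Let $\delta=10^{-4}$. Consider a lock of length $N$ with $\beta$-bit secrets. Let $Q$ and $R$ be positive integers with $4\mid R$, $R\ge1/\delta$ and $2^\beta\ge QR$. Put $W=\lfloor\delta QR\rfloor$. For some

$$
d=O(\log N+\beta+Q\log(QR)),
$$

one can use $2^d$ samples of the lock and time $2^{O(d)}$ to construct a DNF $f$ and a sampler for labelled examples. The DNF has at most $2^d$ terms and variables, and the following hold.

- (a) If the lock is $k$-openable, all labels agree with $f$. Moreover, a tree of size $2^{Rk+O(d)}$ computes $f$ on every input.
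- (b) If the lock is $(Q,\delta)$-hiding, then with probability at least $0.99$ over the construction, every tree of size at most $\delta2^W$ has accuracy at most $0.505$.

*Proof.* The input consists of $N$ *gadgets* and $2^\beta$ *cells*. A gadget has one bit for each pair of $R$ players, saying who wins, and one payload bit for each player. A cell has $d$ bits. Let $N'$ be the total number of bits, and put

$$
J=(2R(W+Q)+1)^Q.
$$

Choose $d$ so that $2^d\ge10N'J^2/\delta^2$. Since $N'\le NR^2+2^\beta d$, the stated bound on $d$ suffices.

A *record* is a tuple $\omega=(b,X,p_1,\dots,p_N,\chi)$. Here $b$ is a uniform secret and $X=X(b)$. The players $p_i\in[R]$ and the bit $\chi$ are uniform and independent of everything else. The record *fixes* $R$ coordinates of gadget $i$: player $p_i$ beats every other player, and the payload of $p_i$ is $X_i$.

Sample independent records $\omega_u$ for $u\in\{0,1\}^d$. Let $C_u$ be the subcube on which the coordinates fixed by $\omega_u$ have their prescribed values and cell $b_u$ contains $u$. Let $f$ be the indicator of $\bigcup_{u:\chi_u=1}C_u$. An example is a uniform point of $C_u$ for a uniform $u$, with label $\chi_u$.

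**(a)** In a gadget, a knockout tournament of $R-1$ queries finds the only player who could beat all the others. One more query reads that player's payload. Use this procedure to simulate each query of the opening tree. Then read the cell named by its output, obtaining a string $u$.

On every point of $C_u$, this procedure returns $u$. The subcubes are therefore disjoint, so the labels agree with $f$. Finally, check the coordinates defining $C_u$ one at a time. Output $0$ at the first mismatch, and $\chi_u$ if there is none. This tree computes $f$ everywhere and has size at most $2^{Rk+d}(N'+1)$.

**(b)** For $y\in\{0,1\}^{N'}$, let $y^\omega$ be $y$ with the gadget coordinates fixed by $\omega$ overwritten. Cells are not overwritten in $y^\omega$, and their coordinates count as unfixed.

Run a tree $\mathcal T$ of size at most $\delta2^W$ on $y^\omega$. A gadget *opens* on the first query to one of its fixed coordinates, or on its $(R/4)$th query, whichever comes first. *Stop* the run once it has queried $W$ unfixed coordinates or opened $Q$ gadgets. The run is *good* if it is never stopped and never touches cell $b$.

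*Step 1: for a fresh record and uniform $y$, the run is good with probability at least $1-19\delta$.*

For fixed $\omega$, a leaf whose path has at least $W$ unfixed coordinates is reached with probability at most $2^{-W}$. So the first stopping condition occurs with probability at most $\delta$.

Until it ends or stops, the run makes at most $W+Q$ queries to unopened gadgets. Condition on $y$, $b$, $X$, the players $p_i$ of opened gadgets, and which earlier queries hit fixed coordinates. In an unopened gadget, $p_i$ is then uniform among the players not involved in earlier queries to that gadget. There are at least $R/2$ of these. The next query to the gadget thus hits a fixed coordinate with probability at most $4/R$.

In addition, at most $4(W+Q)/R$ gadgets open by receiving $R/4$ queries. The expected number of openings is therefore at most $8(W+Q)/R\le16\delta Q$. By Markov's inequality, the second stopping condition occurs with probability at most $16\delta$.

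Finally, fix $y$ and all the $p_i$. The stopped run is a depth-$Q$ tree on $X$, because it needs $X_i$ only when gadget $i$ opens. Each of its leaves determines a set of at most $W$ touched cells. By hiding, this set contains $b$ with probability at most $W2^{-\beta}+\delta\le2\delta$.

*Step 2: for fixed $\mathcal T$ and $y$, good runs reach at most $J$ different leaves, over all possible records.*

For each opening, record its index among the queries to unopened gadgets, together with $p_i$ and $X_i$. This list, with $y$ and $\mathcal T$, suffices to replay the run. There are at most $J$ such lists.

*Step 3: passing to the sampled records.*

For a string $y$, a conjunction $\Gamma$ and a bit $c$, let $E(y,\Gamma,c)$ be the following event about a record: $y^\omega$ satisfies $\Gamma$, no variable of cell $b$ occurs in $\Gamma$, and $\chi=c$. There are at most $2\cdot6^{N'}$ such events. By Hoeffding's inequality and the choice of $d$, with probability at least $0.99$ every one has frequency among the $\omega_u$ within $\delta/J$ of its probability. Assume this holds. The assumption does not refer to any tree.

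Now fix any $\mathcal T$ of the allowed size, and any $y$. For each leaf from Step 2, take the event $E(y,\Gamma,c)$ in which $\Gamma$ is the path to the leaf and $c$ is the opposite of its label. These events are disjoint. Since $\chi$ is independent of the run, their total probability is at least $\frac12\Pr_\omega[\text{good}]$. Their total frequency is smaller by at most $\delta$.

If $\omega_u$ lies in one of these events, writing $u$ into cell $b_u$ of $y^{\omega_u}$ does not change the leaf reached. So $\mathcal T$ errs on the resulting point of $C_u$. That point is uniform in $C_u$ when $y$ is uniform. Averaging over $y$, the error of $\mathcal T$ is at least $\frac12(1-19\delta)-\delta>0.495$. ∎

### Proof of Theorem 2

In both parts we give the DNF $f$ to the learner and use it to answer queries.

**(a)** Consider an $r$-Clique instance whose vertices have $\ell$-bit names, where $\ell$ is the ceiling of the logarithm of the number of vertices. If $r>\ell^{1/10}$, brute force takes time bounded by a function of $r$. Otherwise we use the standard encoding of Clique as a sum puzzle, with no oracle.

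Vectors have an $\ell$-bit block for each ordered pair $(i,j)$ of distinct elements of $[r]$. There are two kinds of lists.

- For each $i$, a list has one entry per vertex. The entry contains that vertex's name in every block $(i,j)$.
- For each $i<j$, a list has one entry per ordered edge $(a,a')$. The entry contains $a$ in block $(i,j)$ and $a'$ in block $(j,i)$.

All other blocks are zero. There are at most $r^2$ lists, and the puzzle has a solution exactly when there is an $r$-clique.

Apply Lemmas 4 and 7 with

$$
\lambda=\beta=\lceil3\log\ell\rceil,\qquad Q=\lceil\ell/\log\ell\rceil,\qquad R=4\lceil\sqrt\ell\rceil.
$$

If there is a clique, the lock is $k$-openable with $k=O(r^2\log\ell)=O(\sqrt\ell)$. Otherwise it is $(Q,o(1))$-hiding. Both $d$ and $Rk$ are $O(\ell)$.

In polynomial time we obtain an $(n,Z)$-gap instance with $n=2^{O(\ell)}$ and $Z=2^{\Omega(\ell^{3/2}/\log\ell)}$. Since $Z$ is superpolynomial in $n$, a polynomial-time query learner decides it.

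**(b)** Apply Proposition 5 with $k$ a power of two of order $(m/\log m)^{1/3}$. Then $\ell=\Theta(m^{2/3}\log^{1/3}m)$. Apply Lemma 7 with

$$
Q=\lceil\ell/\log m\rceil,\qquad R=\ell/k,\qquad \beta=\lceil\log(QR)\rceil.
$$

Here $Q\le m$, $QR=\Theta(m)$, $d=O(\ell)$ and $Rk=\ell$. In time $2^{O(\ell)}$ we obtain an $(n,2^{\Omega(m)})$-gap instance with $\log n=\Theta(\ell)$.

We have $m=\Theta\big(\log n\cdot\sqrt{\log n/\log\log n}\big)$. A query learner running in time $n^{\varepsilon\sqrt{\log n/\log\log n}}$, for small $\varepsilon$, would therefore solve Formula-SAT in time $2^{O(\varepsilon m)}$. ∎

## 6. Small hypotheses are hard to find

This section is independent of Sections 3–5 and uses fresh notation. Trees of logarithmic depth can be learned with polynomial-size hypotheses in quasipolynomial time, by dynamic programming. The targets here must therefore be deep.

We use the PCP theorem [ALMSS] in the following form. For some constant $\eta>0$, 3SAT reduces in polynomial time to distinguishing satisfiable 3CNFs from those in which every assignment violates at least an $\eta$ fraction of the clauses. Let $\varphi$ be such an instance, with at most $m$ variables and clauses.

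**Proposition 8.** For each fixed $h\ge4$, one can construct from $\varphi$ an $(n,Z)$-gap instance with

$$
\log n=O(m^{4/h}),\qquad Z\ge n^{(\log n)^{1/(8h)}},
$$

and with construction and sampling time $\mathrm{poly}(n)$. The No guarantee also holds for DNFs with at most $Z$ terms.

Let $a$ be the least power of two with $a^{h^2}\ge m$. Put

$$
B=a^h,\qquad L_j=a^{j+1}\quad(0\le j\le h),\qquad U=a^{3h+2}.
$$

### 6.1 A test that short lists cannot pass

Place the variables at leaves of a complete $B$-ary tree of height $h$, with the leaves at level $0$. The *digest* of a leaf is its bit. A *label* for an internal node is a $B$-tuple of digests, one for each child.

For $1\le j<h$, level $j$ has a *key* $\kappa_j\in\mathbb F_{2^{5L_j}}$. The digest of a level-$j$ label $(d_0,\dots,d_{B-1})$ is $\sum_id_i\kappa_j^i$, where the $d_i$ are padded with zeros to become field elements. Two distinct labels collide with probability at most $B2^{-5L_j}$ over the key.

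An *item of level $j$*, for $1\le j\le h$, consists of a level-$j$ node, keys $\kappa_1,\dots,\kappa_{j-1}$, and a label. It does not include $\kappa_j$. An assignment $x$ determines one *honest* item for each node and each choice of lower keys. The number of honest items of level $j$ is at most

$$
a^{h^2}2^{5(L_1+\dots+L_{j-1})}<2^{7L_{j-1}}. \tag{3}
$$

A *test* $\tau$ consists of all the keys and a sequence of $\nu=\lceil3L_h/\eta\rceil$ clauses. An *answer* to $\tau$ labels all internal ancestors of the variables in these clauses, subject to two conditions:

- the digest of each non-root label equals the corresponding entry of its parent's label;
- the bits in the level-1 labels satisfy the $\nu$ clauses.

Using the keys of $\tau$, we regard an answer as a set of items. If $x$ satisfies $\varphi$, every test has an answer $A_x(\tau)$ consisting of honest items.

The number of items, tests and test–answer pairs is $2^{O(\nu BL_{h-1})}=2^{O(a^{3h+1})}\le2^U$.

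**Lemma 9.** Let $\varphi$ be a No instance. Let $S$ contain at most $2^{2L_j}$ items of level $j$, for each $j$. Then a uniformly random test has an answer contained in $S$ with probability $o(1)$, uniformly in $S$.

*Proof.* Choose the keys in order. Given $\kappa_1,\dots,\kappa_{j-1}$, consider the level-$j$ items of $S$ that carry these keys. Except with probability $2^{4L_j}\cdot B2^{-5L_j}=o(1)$, their distinct labels receive distinct digests. Suppose this holds for every $j<h$.

Each root label in $S$ now determines an assignment. Working downward, give each child the unique label in $S$, for that node and these keys, that has the required digest. If there is none, set all variables below the child to zero.

Any answer contained in $S$ agrees with the assignment determined by its root label. There are at most $2^{2L_h}$ such assignments, and they do not depend on the sampled clauses. The probability that one of them satisfies all $\nu$ clauses is at most $2^{2L_h}e^{-3L_h}=o(1)$. ∎

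### 6.2 Proof of Proposition 8

Take $r_j=U/L_{j-1}$ *copies* of level $j$. There are two kinds of variables.

- For each level-$j$ item $I$ and each $i\in[r_j]$, there is a variable $y_{i,I}$, belonging to copy $i$ of level $j$.
- For each $\mathbf i=(i_1,\dots,i_h)\in\prod_j[r_j]$, each test $\tau$ and each answer $A$ to $\tau$, there is a variable $z_{\mathbf i,\tau,A}$.

There are at most $2^{2U}$ variables.

To draw a *positive example* $e$, set each level-$j$ variable $y_{i,I}$ to $1$ independently with probability $2^{-L_j}$. Then set

$$
z_{\mathbf i,\tau,A}=\bigvee_{I\in A}y_{\,i_{\mathrm{level}(I)},\,I}.
$$

To draw a *negative example* $e'$, draw a positive example $e$ and choose $\mathbf i$ and $\tau$ uniformly. For every $j$, set all $y$-variables in copy $i_j$ of level $j$ to zero. Set $z_{\mathbf i,\tau,A}=1$ for every answer $A$ to $\tau$. Leave all other variables unchanged.

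The sampler outputs a positive example with label $1$ or a negative example with label $0$, each with probability $1/2$.

**Yes case.** Fix a satisfying assignment $x$. In each copy, scan the variables of the honest items until the first $1$. Call the copy *clean* if there is none. By (3), these scans have at most $\prod_j2^{7L_{j-1}r_j}=2^{7hU}$ outcomes in total.

Next scan the variables $z_{\mathbf i,\tau,A_x(\tau)}$, over all $\tau$ and all $\mathbf i$ consisting of clean copies. Output $0$ at the first $1$, and output $1$ if there is none.

In a positive example, all these variables are zero. In a negative example, the chosen copies are clean, so one of these variables is $1$. The tree is therefore always correct. Its size is at most $2^{7hU}(2^{2U}+1)$, which is at most $n:=2^{10hU}$.

**No case.** Fix a conjunction $t$. Let $S_{j,i}$ be the set of level-$j$ items that occur in some answer $A$ for which $t$ contains a literal $\neg z_{\mathbf i,\tau,A}$ with $i_j=i$. Say that $t$ *spoils* copy $i$ of level $j$ if either:

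- $t$ contains a positive $y$-literal from that copy; or
- $|S_{j,i}|>2^{2L_j}$.

A positive example satisfying $t$ must have, in each spoiled copy, either one specified $1$ or more than $2^{2L_j}$ specified zeros. Either requirement has probability at most $2^{-L_j}$, and different copies are independent.

Call $t$ *rare* if it spoils more than $r_j/\sqrt a$ copies of some level $j$. A rare conjunction accepts a positive example with probability at most

$$
2^{-L_jr_j/\sqrt a}=2^{-U\sqrt a}.
$$

Suppose $t$ is not rare, and fix a positive example $e$ satisfying it. Consider the random negative example $e'$ derived from $e$. With probability at least $1-h/\sqrt a$, no chosen copy is spoiled. In that case $e'$ can violate $t$ only through a literal $\neg z_{\mathbf i,\tau,A}$ with the chosen $\mathbf i$ and $\tau$. The presence of such a literal implies $A\subseteq\bigcup_jS_{j,i_j}$. By Lemma 9, this has probability $o(1)$ over $\tau$.

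Now let $F$ be a DNF with at most $Z=2^{U\sqrt a/2}$ terms. Its rare terms together accept $e$ with probability $o(1)$. If $e$ satisfies a term that is not rare, the first such term also accepts $e'$ with probability $1-o(1)$. So the accuracy of $F$ is

$$
\tfrac12\Pr[F(e)=1]+\tfrac12\Pr[F(e')=0]\le\tfrac12+\tfrac12\Pr[F(e)=1,\ F(e')=0]=\tfrac12+o(1).
$$

Every tree of size at most $Z$ is such a DNF.

Finally, $\log n=10ha^{3h+2}=O(m^{4/h})$ and $Z=n^{\sqrt a/(20h)}\ge n^{(\log n)^{1/(8h)}}$. ∎

### Proof of Theorem 3

A 3SAT instance of length $m_0$ gives a PCP instance with $m=\mathrm{poly}(m_0)$. Given $K$, choose $h$ large enough that $m^{4K/h}=o(m_0^\gamma)$, and put $c=1/(8h)$. A learner with the stated time and output size decides the instance of Proposition 8 in time $2^{O((\log n)^K)}=2^{o(m_0^\gamma)}$. This contradicts the assumption.

For the last assertion, take $K=2$ and note that running time bounds output size. ∎

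## 7. What remains open

For query learners, the exponent now lies between $\tilde\Omega(\sqrt{\log n})$ and $O(\log n)$ under Hypothesis F. We do not determine it. The reduction in Theorem 3 takes subexponential time, so it does not establish hardness under $\mathrm{NP}\ne\mathrm{RP}$ alone. Our targets are not juntas, unlike those of [KST1], and our results say nothing about the uniform distribution.

## References

- [ABFKP] M. Alekhnovich, M. Braverman, V. Feldman, A. Klivans, T. Pitassi. The complexity of properly learning simple concept classes. *JCSS*, 2008.
- [ABK] S. Aaronson, S. Ben-David, R. Kothari. Separations in query complexity using cheat sheets. *STOC*, 2016.
- [AHIV] S. Ames, C. Hazay, Y. Ishai, M. Venkitasubramaniam. Ligero: Lightweight sublinear arguments without a trusted setup. *CCS*, 2017.
- [ALMSS] S. Arora, C. Lund, R. Motwani, M. Sudan, M. Szegedy. Proof verification and the hardness of approximation problems. *JACM*, 1998.
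- [Bsh] N. Bshouty. Exact learning Boolean functions via the monotone theory. *Information and Computation*, 1995.
- [CMS] A. Chattopadhyay, N. Mande, S. Sherif. The log-approximate-rank conjecture is false. *JACM*, 2020.
- [E1] ETH is Dead, Long Live SH. arXiv:2611.02650, 2026.
- [E2] After ETH: Foundations of Subexponential Parameterized Algorithms. arXiv:2612.03668, 2026.
- [EH] A. Ehrenfeucht, D. Haussler. Learning decision trees from random examples. *Information and Computation*, 1989.
- [FS] A. Fiat, A. Shamir. How to prove yourself. *CRYPTO*, 1986.
- [GKR] S. Goldwasser, Y. Kalai, G. Rothblum. Delegating computation: Interactive proofs for muggles. *JACM*, 2015.
- [GR08] V. Guruswami, A. Rudra. Explicit codes achieving list decoding capacity. *IEEE Transactions on Information Theory*, 2008.
- [GR26] V. Guruswami, X. Ren. Almost optimal FPT inapproximability for k-SetCover. arXiv:2609.19685, 2026.
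- [HIOS] I. Haitner, Y. Ishai, E. Omri, R. Shaltiel. Parallel hashing via list recoverability. *CRYPTO*, 2015.
- [Hir] S. Hirahara. NP-hardness of learning programs and partial MCSP. *FOCS*, 2022.
- [Kil] J. Kilian. A note on efficient zero-knowledge proofs and arguments. *STOC*, 1992.
- [KST1] C. Koch, C. Strassle, L.-Y. Tan. Superpolynomial lower bounds for decision tree learning and testing. *SODA*, 2023. arXiv:2210.06375.
- [KST2] C. Koch, C. Strassle, L.-Y. Tan. Properly learning decision trees with queries is NP-hard. *FOCS*, 2023. arXiv:2307.04093.
- [KST3] C. Koch, C. Strassle, L.-Y. Tan. Superconstant inapproximability of decision tree learning. *COLT*, 2024. arXiv:2407.01402.
- [KST4] C. Koch, C. Strassle, L.-Y. Tan. Fast decision tree learning solves hard coding-theoretic problems. *FOCS*, 2024. arXiv:2409.13096.
- [LZ] B. Lin, X. Zheng. Near-logarithmic inapproximability of parameterized Set Cover. arXiv:2609.19623, 2026.
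- [Mar] D. Marx. Completely inapproximable monotone and antimonotone parameterized problems. *JCSS*, 2013.
- [Sho] V. Shoup. Lower bounds for discrete logarithms and related problems. *EUROCRYPT*, 1997.
- [Tha] J. Thaler. *Proofs, Arguments, and Zero-Knowledge*. Foundations and Trends in Privacy and Security, 2022.
- [Var] G. Vardi. Hardness of learning juntas and decision trees from subexponential LWE. arXiv:2611.41514, 2026.
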